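\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\tran}{\mathsf{T}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
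\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\title[]{A local limit theorem for eigenvalues and eigenvectors of non-Hermitian random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider an $n\times n$ matrix with real i.i.d.\ subgaussian entries. We show that in the bulk of the spectrum, away from the real axis, the joint intensity of any fixed number of eigenvalues and of their entire eigenvectors is the same as for a Gaussian matrix, up to a relative error $n^{-1/2+\e}$ and an additive error $\exp(-n^c)$. If the entries have a bounded density, this holds on all Borel sets. For general entries, random signs included, it holds at resolution $\exp(-n^{1-\e})$. It follows that an eigenvector can be coupled with a uniform random unit vector in all $n$ coordinates at once. We also obtain no-gaps delocalization with the exact constant, and the limit law of the smallest distance between eigenvalues.
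\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $A$ be an $n\times n$ matrix with real i.i.d.\ entries of mean zero and unit variance. When the entries are normal, $A$ is the real Ginibre matrix $G$. Its eigenvalue correlations are explicit \cite{Ed,SW,BS}, and the law of its eigenvectors is invariant under rotations. Other distributions offer neither formulas nor invariance. Still, as Rudelson and Vershynin point out in \cite{RV16}, one expects an eigenvector of $A$ to be close in law to a uniform random point of the sphere.

This expectation has been tested one property at a time. Rudelson and Vershynin showed that eigenvectors have no large coordinates \cite{RV15}, and that they put substantial mass on every large set of coordinates \cite{RV16}. The second property is called \emph{no-gaps delocalization}. For i.i.d.\ matrices it was sharpened by Luh and O'Rourke \cite{LO} and by Lytova and Tikhomirov \cite{LT}, whose bounds are optimal up to logarithmic factors. Cipolloni and Landon \cite{CL} found the optimal order of the largest coordinate. Asymptotic normality of finitely many coordinates is the subject of \cite{DYYY,OsEv}. For recent results of this kind on Wigner matrices, see \cite{BL,Os26}.

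Eigenvalues have a parallel history. Tao and Vu \cite{TV} proved that their local statistics are universal if four moments of the entries are Gaussian. In the bulk this restriction was removed by Maltsev and Osman \cite{MO} for complex matrices, and by Dubova and Yang \cite{D-Y} and Osman \cite{Os} for real ones. These are theorems on weak convergence at the scale of the mean spacing.

\subsection{Intensities of eigenpairs}

Our aim is a comparison of $A$ with $G$ that does not refer to any particular property. An \emph{eigenpair} is a point $(\lambda,v)\in\CC\times\CC\P^{n-1}$ formed by a simple eigenvalue and its unit right eigenvector, taken up to phase. We measure distances between eigenpairs by $|\lambda-\lambda'|+\min_{|\omega|=1}\|v-\omega v'\|_2$. Fix $k\ge1$, and for a Borel set $S\subset(\CC\times\CC\P^{n-1})^k$ let
\[
\mu_A(S)=\E\,\#\{\text{ordered $k$-tuples of distinct eigenpairs of $A$ that lie in $S$}\}.
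\]
The usual $k$-point correlation function is obtained from $\mu_A$ by forgetting the eigenvectors. The spectrum is symmetric about the real axis, so we work in the upper half-plane. For fixed $\delta\in(0,1/4)$, set
\[
\DD=\{z\in\CC:\ |z|\le1-\delta,\ \im z\ge\delta\},\qquad \XX=\sqrt n\,\DD\times\CC\P^{n-1}.
\]
Eigenpairs in $\XX$ will be called \emph{bulk} eigenpairs.

\subsection{Main results}

\begin{assumption}[Distribution of entries]\label{A}
The entries of $A$ are independent copies of a real random variable $\xi$ with $\E\xi=0$, $\E\xi^2=1$ and $\E\exp(\xi^2/K^2)\le2$.
\end{assumption}

The statement is cleanest when the entries have a density.

\begin{theorem}[Universality of eigenpairs: continuous distributions]\label{thm:cont}
Let $A$ satisfy Assumption~\ref{A}, and suppose that $\xi$ has a density bounded by $K$. Let $\e>0$. Then for $n\ge n_0$ and every Borel set $S\subset\XX^k$,
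\[
|\mu_A(S)-\mu_G(S)|\le n^{-1/2+\e}\mu_G(S)+e^{-n^c}.
\]
Here $n_0$ and $c>0$ depend only on $K,k,\delta,\e$.
\end{theorem}

The set $S$ may involve all coordinates of the eigenvectors in an arbitrary way. Since the main error is relative, the theorem applies to rare events. In particular it controls all bulk eigenvectors simultaneously.

For discrete entries the measure $\mu_A$ is atomic, so some blurring is necessary. Very little of it suffices.

\begin{theorem}[Universality of eigenpairs: general distributions]\label{thm:gen}
Let $A$ satisfy Assumption~\ref{A} and let $\e>0$. For a Borel set $S\subset\XX^k$, let $S^+$ be its neighborhood of radius $\exp(-n^{1-\e})$. Then for $n\ge n_0$,
\[
\mu_A(S)\le(1+n^{-1/2+\e})\,\mu_G(S^+)+e^{-n^c},\qquad
\mu_G(S)\le(1+n^{-1/2+\e})\,\mu_A(S^+)+e^{-n^c}.
\]
Moreover, all eigenvalues of $A$ in $\sqrt n\,\DD$ are simple with probability at least $1-e^{-n^c}$. Here $n_0$ and $c>0$ depend only on $K,k,\delta,\e$.
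\end{theorem}

There are only $2^{n^2}$ sign matrices, so for reasons of volume the radius cannot be reduced below $e^{-Cn}$.

\subsection{Consequences}

In the next three statements we only require Assumption~\ref{A}. Let $u$ be uniformly distributed on the unit sphere of $\CC^n$. We write $v\approx u$ if, for a suitable choice of the phase of $v$,
\[
|v_j-u_j|\le n^{-1/2+\e}|u_j|\qquad\text{for all }j=1,\dots,n.
\]

\begin{corollary}[Eigenvectors are uniformly distributed]\label{cor:unif}
For every closed set $T\subset\CC\P^{n-1}$,
\[
\E\,\#\{\text{bulk eigenvectors of $A$ in }T\}\le(1+o(1))\,\frac{|\DD|\,n}{\pi}\;\P\{v\approx u\text{ for some }v\in T\}+e^{-n^c},
\]
where $|\DD|$ is the area of $\DD$ and $o(1)$ is uniform in $T$.
\end{corollary}

The expected number of bulk eigenvectors is $(1+o(1))|\DD|n/\pi$. By Strassen's coupling theorem, an eigenvector $v$ drawn from the normalized intensity can therefore be coupled with $u$ so that $v\approx u$ with probability $1-o(1)$. Applying the corollary to small sets $T$ instead, one gets statements like the following.

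\begin{corollary}[Delocalization with exact constants]\label{cor:nogaps}
Let $\ell/\log n\to\infty$ and $\ell/n\to0$. With probability $1-o(1)$, every bulk unit eigenvector $v$ satisfies
\[
\min_{|I|=\ell}\|v_I\|_2=(1+o(1))\frac{\ell}{\sqrt2\,n},\qquad \|v\|_\infty^2\le(2+o(1))\frac{\log n}{n}.
\]
\end{corollary}

Theorem~\ref{thm:gen} contains bulk universality for non-real eigenvalues, and extends it far below the mean spacing. Here is an example. Its Gaussian case is due to Lopatto and Meeker \cite{LM}; for general entries, polynomial lower bounds on the gaps were obtained by Ge \cite{Ge}.

\begin{corollary}[The smallest gap]\label{cor:gap}
Let $s_n$ be the smallest distance between two bulk eigenvalues of $A$. Then $\P\{n^{1/4}s_n>t\}\to\exp(-|\DD|t^4/4\pi)$ for every $t>0$.
\end{corollary}

\begin{remark}
We do not treat the edge of the spectrum, the vicinity of the real axis, or the joint law of left and right eigenvectors. Independence of the rows is essential to our method, so the dependent entries allowed in \cite{RV16} are not covered either.
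\end{remark}

\section{Outline of the argument}

The universality proofs cited above rest on local laws, on matrices with a sizable Gaussian component, and on moment matching. We use none of these. We compute the density of $\mu_A$ directly.

\subsection{Reduction to conditioned determinants}

The real and imaginary parts of $k$ eigenvectors span an invariant subspace of dimension $m=2k$. If $V$ is an orthonormal basis of it, then $AV=\sqrt n\,VM$ for some $m\times m$ matrix $M$. The density of $\mu_A$ at $(V,M)$ is the density of the event $AV=\sqrt n\,VM$, multiplied by the conditional expectation of a product of $m$ determinants. This change of variables goes back to Edelman \cite{Ed}, and it is applied in \cite{MO,D-Y,Os} to the Gaussian component of the matrix. We apply it to $A$ itself. This is possible because the rows of $A$ \emph{remain independent} after the conditioning.

\subsection{The three difficulties}

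\subsubsection{Arithmetic structure}
Each row requires a local central limit theorem, which is false if $V$ is localized or close to a lattice. We exclude such $V$ in advance, using the least common denominator and the covering method of Rudelson and Vershynin \cite{RV08,RV16}.

\subsubsection{Accumulation of errors}
Each of the $n$ rows deviates from a Gaussian row by about $n^{-1/2}$. To sum these deviations, we write the determinants as integrals over anticommuting variables and expand the logarithm of the result. Such integrals were used by Afanasiev \cite{Af} for unconditioned characteristic polynomials. The expansion is justified by a zero-free estimate, which we prove by induction in the manner of Dobrushin \cite{Do}.

\subsubsection{The fourth moment}
Neither of the two factors in the density is universal; both depend on $\E\xi^4$. The two dependences cancel when $M$ is a normal matrix, and $M$ turns out to be almost normal with high probability.

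\subsection{Organization of the argument}

Section~\ref{s:prelim} collects background. In Section~\ref{s:red} we reduce Theorem~\ref{thm:cont} to a regularity theorem and a comparison theorem. The first is proved in Section~\ref{s:reg} and the second in Sections~\ref{s:rows}--\ref{s:comp}. Section~\ref{s:gen} deals with general distributions, and Section~\ref{s:cor} with the corollaries.

\section{Notation and preliminaries}\label{s:prelim}

We put $m=2k$ and assume that $\e<1/10$. In the proofs, $C,c>0$ and the constants implicit in $O(\cdot)$ and $\asymp$ depend only on $K,k,\delta$. We set
\[
L=n^\alpha,\qquad D_0=\exp(n/L^5),\qquad \sigma=D_0^{-1/2}.
\]
The number $\alpha>0$ is chosen last, so small that every power $L^C$ below is at most $n^{\e/10}$. The dimension $n$ is always large enough.

We write $|x|$ for the Euclidean norm, $x\cdot y$ for the bilinear dot product, and $\phi$ for the characteristic function of $\xi$. We will use that $\P\{\|A\|>C\sqrt n\}\le e^{-n}$, and that a row $a$ of $A$ satisfies $\P\{|a\cdot x|>t\}\le2e^{-ct^2}$ for each fixed unit vector $x$; see \cite{Ve}.

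Given $z_1,\dots,z_k\in\DD$, we always put $z_{k+a}=\bar z_a$, $\lambda_a=\sqrt n\,z_a$, $Z=\diag(z_1,\dots,z_m)$, and
\begin{equation}\label{eq:Theta}
\Theta=n^{k^2/2}\exp\Big(\frac n2(\|Z\|_\HS^2-m)\Big)\prod_{a<b\le k}\frac1{1+|\lambda_a-\lambda_b|^2}.
\end{equation}

\subsection{The Ginibre ensemble}

Let $e_N(x)=\sum_{l\le N}x^l/l!$ and
$P=\big|\Pf[(\lambda_a-\lambda_b)e_{n-2}(\lambda_a\lambda_b)]_{a,b\le m}\big|$.
We need two exact formulas, see \cite{SW,BS,TZ}. The $k$-point correlation function of the non-real eigenvalues of $G$ equals
\begin{equation}\label{eq:corr}
(2\pi)^{-k/2}\,P\prod_{a\le k}e^{-\re\lambda_a^2}\operatorname{erfc}(\sqrt2\im\lambda_a).
\end{equation}
If $G'$ is a real Ginibre matrix of size $n-m$, then
\begin{equation}\label{eq:charpol}
\E\prod_{a\le m}\det(G'-\lambda_a)=\frac{P\,\prod_{j=1}^k(n-2j)!}{\prod_{a<b\le m}|\lambda_a-\lambda_b|}.
\end{equation}

\begin{lemma}[Gaussian asymptotics]\label{lem:gin}
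Uniformly over distinct $z_1,\dots,z_k\in\DD$, the correlation function \eqref{eq:corr} equals $(1+o(1))\rho_k$, where
\[
\rho_k=\det\Big[\tfrac1\pi e^{\lambda_a\bar\lambda_b-|\lambda_a|^2/2-|\lambda_b|^2/2}\Big]_{a,b\le k}\asymp\prod_{a<b\le k}\min(1,|\lambda_a-\lambda_b|^2).
\]
Moreover, $\E\prod_{a\le m}\det(G'/\sqrt n-z_a)\asymp\Theta$.
\end{lemma}

\begin{proof}
By Stirling's formula and the asymptotics of $\operatorname{erfc}$, it is enough to prove the bound on $\rho_k$ and the relation
$P=(1+o(1))\,\rho_k\prod_{a\le k}2\pi(\im\lambda_a)e^{|\lambda_a|^2}$.

We may argue along a subsequence on which each $z_a$ converges and each difference $\lambda_a-\lambda_b$ either converges or tends to infinity. This splits $\lambda_1,\dots,\lambda_m$ into clusters, which come in conjugate pairs. Choose a center in each cluster, conjugate centers for conjugate clusters, and write $\lambda_a=w_a+x_a$ with $w_a$ the center. Divide row and column $a$ of the Pfaffian by $n^{1/4}\exp(|w_a|^2/2+\bar w_ax_a)$.

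For $|x|\le(1-\delta)n$ we have $|e_{n-2}(x)-e^x|\le e^{|x|-cn}$. So the entry $(a,b)$, as an entire function of $x_a,x_b$, converges locally uniformly. The limit is $2\ii\,(\lim\im z_a)\,e^{x_ax_b}$ if $w_b=\bar w_a$, and zero otherwise. The Pfaffian is divisible by the Vandermonde determinant of each cluster. By Cauchy's formula, the quotient converges locally uniformly too. The same reasoning applies to $\rho_k$.

Up to the stated factors, both limits are the product, over the clusters in the upper half-plane, of $\det[e^{x_a\bar x_b}]/\prod_{a<b}|x_a-x_b|^2$. By the Cauchy--Binet formula, this ratio is at least $\prod_{l<q}1/l!$ for a cluster of size $q$. Thus the limits are finite and positive, and both claims follow.
\end{proof}

\subsection{Anticommuting variables}

We work in the exterior algebra over $\CC$ with generators $\bar\psi_{ja},\psi_{ja}$, where $j\in[n]$ and $a\in[m]$. The index $j$ is called a \emph{site}. We write $\Psi_j=(\bar\psi_j,\psi_j)$ for the column of the $2m$ generators at $j$, and $\Psi$ for the column of all generators. Even elements commute with everything. The integral $\int X$ is the coefficient of $\prod_{j,a}\bar\psi_{ja}\psi_{ja}$ in $X$.

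The following facts can be found in \cite[Appendix A]{CSS}. First,
\begin{equation}\label{eq:berezin}
\int\exp\Big(\sum_{a,i,j}X^{a}_{ij}\bar\psi_{ia}\psi_{ja}\Big)=\prod_a\det X^a.
\end{equation}
Second, $\int\exp(\frac12\Psi^\tran H\Psi)=\pm\Pf H$ for skew-symmetric $H$. If $H$ is invertible, the normalized integral with this weight obeys Wick's rule with covariance $-H^{-1}$. That is, the average of a monomial is a signed sum, over the pairings of its generators, of products of entries of $-H^{-1}$.

For $X=\sum_Ix_I\Psi_I$, expanded in monomials, define
\[
\|X\|=\sum_I|x_I|(8m)^{|I|},\qquad \|X\|_\loc=\max_j\sum_{I\text{ meets site }j}|x_I|(8m)^{|I|}.
\]
The first norm is submultiplicative. Error terms in the algebra refer to it.

\section{Reduction of eigenpair statistics to conditioned determinants}\label{s:red}

We will prove Theorem~\ref{thm:cont} in a slightly more general setting, which prepares for discrete entries.

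\begin{assumption}[Smoothness]\label{B}
Assumption~\ref{A} holds, and either $\xi$ has a density bounded by $K$, or $\xi$ is a sum of two independent variables one of which is $N(0,\sigma^2)$.
\end{assumption}

By a \emph{pair} $(V,M)$ we mean a matrix $V\in\R^{n\times m}$ with orthonormal columns, together with a matrix $M\in\R^{m\times m}$ whose eigenvalues are distinct points $z_1,\dots,z_k\in\DD$ and their conjugates. An unordered $k$-tuple of bulk eigenpairs of $A$ is encoded by a pair with $AV=\sqrt n\,VM$. This pair is unique up to the change of basis $(V,M)\mapsto(VO,O^\tran MO)$. Choosing the basis at random, we view $\mu_A$ as a measure on pairs.

Let $V_j\in\R^m$ be the rows of $V$, and put
\[
g_j=\sqrt n\,V_j,\qquad y_j=M^\tran g_j.
\]
In terms of the rows $a_i$ of $A$, the equation $AV=\sqrt n\,VM$ reads $V^\tran a_i=y_i$ for all $i$.

\begin{lemma}[Density of eigenpairs]\label{lem:KR}
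Suppose that $A$ has a density $f$. Then $d\mu_A=c_{n,k}\,\ZZ_A(V,M)\,dV\,dM$, where $dV$ is the invariant probability measure, $c_{n,k}$ does not depend on $f$, and
\[
\ZZ_A(V,M)=\int_{\{X:\ XV=\sqrt nVM\}}f(X)\prod_{a\le m}\det\big(W^\tran XW/\sqrt n-z_a\big)\,dX .
\]
Here the columns of $W$ complete those of $V$ to an orthonormal basis.
\end{lemma}

\begin{proof}
Consider the manifold of all $(X,E)$ such that $E$ is an $m$-dimensional invariant subspace of $X$. It has dimension $n^2$. For fixed $E$, the matrix $X$ ranges over the block upper triangular matrices in the basis $(V,W)$. Its diagonal blocks are $\sqrt nM$ and $X'=W^\tran XW$.

An infinitesimal rotation of $E$ in the direction $WY$ creates the lower left block $\sqrt n\,YM-X'Y$. So the Jacobian of the projection $(X,E)\mapsto X$ is the absolute determinant of this linear function of $Y$, which is $\prod_a|\det(X'-\lambda_a)|$. The absolute values can be dropped since the $\lambda_a$ come in conjugate pairs. The area formula completes the proof.
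\end{proof}

Let $\gamma$ denote the standard normal density on $\R^m$. Rotation invariance and Lemma~\ref{lem:gin} give
\begin{equation}\label{eq:ZG}
\ZZ_G(V,M)=\prod_i\gamma(y_i)\cdot\E\prod_{a\le m}\det(G'/\sqrt n-z_a)\asymp\Theta\prod_i\gamma(y_i).
\end{equation}

\subsection{Regularity and comparison}

The following version of the least common denominator of \cite{RV08,RV16} is convenient for us:
\[
D(V)=\inf\Big\{|\theta|:\ \theta\in\R^m,\ \frac1n\sum_j\dist(\theta\cdot g_j,2\pi\Z)^2<\min(|\theta|^2,L^{-4})\Big\}.
\]

\begin{definition}[Regular pairs]
A pair is \emph{regular} if $\|M\|\le C_0$, $\max_j|g_j|\le L$ and $D(V)\ge D_0$. Here $C_0$ is a sufficiently large constant.
\end{definition}

\begin{theorem}[Invariant subspaces are regular]\label{thm:reg}
Under Assumption~\ref{A}, the following holds with probability at least $1-e^{-L}$. We have $\|A\|\le C\sqrt n$, and a pair $(V,M)$ is regular whenever
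\begin{enumerate}
\item $AV-\sqrt n\,VM$ has at most one non-zero row, and this row has norm at most $1$;
\item no $\lambda_a$ is an eigenvalue of a principal submatrix of $A$ of size $n-1$.
\end{enumerate}
\end{theorem}

The exceptional row will only be needed in Section~\ref{s:gen}. Next, we measure how far the moments of the rows of $V$ are from Gaussian, and how far $M$ is from being normal. With $g\sim N(0,I_m)$, let
\[
d(V)=\max_{p\le4}\Big|\frac1n\sum_jg_j^{\otimes p}-\E g^{\otimes p}\Big|,\qquad \nu(M)=\big(\|M\|_\HS^2-\|Z\|_\HS^2\big)^{1/2}.
\]

\begin{theorem}[Comparison of densities]\label{thm:comp}
Under Assumption~\ref{B}, almost every regular pair satisfies
\[
\Big|\frac{\ZZ_A(V,M)}{\ZZ_G(V,M)}-1\Big|\le e^{\Delta}-1,\qquad\text{where}\quad \Delta=L^C\big(n^{-1/2}+\sqrt n\,d(V)^2+\nu(M)\big).
\]
\end{theorem}

We first show that these two results are all that is needed.

\subsection{Deduction of Theorem~\ref{thm:cont}}\label{s:ded}

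We only use Assumption~\ref{B}. Almost surely, $A$ shares no eigenvalue with a principal submatrix of size $n-1$, because the corresponding resultant is a non-zero polynomial. By Theorem~\ref{thm:reg}, the irregular pairs have mass at most $n^ke^{-L}$ under both $\mu_A$ and $\mu_G$.

Since $\sum_i|y_i|^2=n\|M\|_\HS^2$, formulas \eqref{eq:ZG} and \eqref{eq:Theta} show that the density of $\mu_G$ is $b_n\,n^{O(1)}e^{-n\nu^2/2}$ for some number $b_n$. On a ball of radius $1/n$ around a fixed normal matrix with distinct eigenvalues, we have $n\nu^2\le C$. The total mass of $\mu_G$ is at most $n^k$, so $b_n\le n^C$. Thus
\begin{equation}\label{eq:muG}
d\mu_G\le n^Ce^{-n\nu(M)^2/2}\,dV\,dM .
\end{equation}

Next, extend each monomial $p$ of degree at most $4$ from the ball of radius $L$ to a $CL^3$-Lipschitz function $\tilde p$ on $\R^m$. Then $\frac1n\sum_j\tilde p(g_j)$ is a $CL^3$-Lipschitz function of $V$ in the Hilbert--Schmidt norm, and its mean is $\E p(g)+O(1/n)$. A $1$-Lipschitz function of $V$ deviates from its mean by $t$ with probability at most $2e^{-cnt^2}$, by concentration on $SO(n)$ \cite{Ve}. Hence
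\begin{equation}\label{eq:dV}
\int_{\max_j|g_j|\le L}\exp\big(n\,d(V)^2/L^{7}\big)\,dV\le C.
\end{equation}

Put $\tau=n^{-1/2+\e/4}$. On regular pairs with $d,\nu\le\tau$, Theorem~\ref{thm:comp} gives $|d\mu_A/d\mu_G-1|\le n^{-1/2+\e}$. On all regular pairs we have $\Delta\le1+nd^2/2L^7+n\nu^2/4$. So, by \eqref{eq:muG} and \eqref{eq:dV}, the integral of $e^\Delta d\mu_G$ over the remaining regular pairs is at most $n^C\exp(-cn\tau^2/L^7)\le e^{-L}$. This integral bounds their mass under both measures. Altogether,
\begin{equation}\label{eq:main}
|\mu_A(S)-\mu_G(S)|\le n^{-1/2+\e}\mu_G(S)+e^{-L/2}.
\end{equation}
This proves Theorem~\ref{thm:cont}. \qed

\section{Invariant subspaces are delocalized and unstructured}\label{s:reg}

Here we prove Theorem~\ref{thm:reg}. We work on the event $\|A\|\le C\sqrt n$. By a union bound, we may fix the index $i$ of the exceptional row. Any pair as in the theorem satisfies $\sqrt n\|M\|\le\|A\|+1$, so $\|M\|\le C_0$. Consequently $\|M^{-1}\|\le\|M\|^{m-1}/|\det M|\le C$.

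\subsection{Delocalization}

Fix $j$. The $j$-th row of the equation gives $|g_j|\le C(|V^\tran a_j|+1)$. So it is enough to show that $|a_j\cdot x|\le CL^{2/3}$ for every unit vector $x$ in the range of every $V$ as in the theorem. We will see that the other rows confine $x$ to a small family.

Let $B$ be the matrix $A$ without its $j$-th row and column. Let $b$, $V'$, $x'$ be the $j$-th column of $A$, the matrix $V$ and the vector $x$, each without its $j$-th row. The columns of $BV'-\sqrt n\,V'M$ are linear combinations of $b$ and $e_i$, where $e_i$ is omitted if $i=j$. Let $\chi$ be the characteristic polynomial of $\sqrt nM$. Telescoping the powers of $B$ and using $\chi(\sqrt nM)=0$, we get
\[
\chi(B)\,x'=q_1(B)\,b+q_2(B)\,e_i
\]
for some real polynomials $q_1,q_2$ of degree less than $m$.

The matrix $\chi(B)$ is invertible by assumption. By Cramer's rule, $x'$ is proportional to a vector $p=(p_l)$ whose coordinates are polynomials of degree at most $n$ in the $3m$ coefficients of $\chi,q_1,q_2$. These polynomials do not depend on the row $a_j$.

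A family of $N\ge s$ real polynomials of degree at most $d$ in $s$ variables has at most $(CNd)^s$ sign patterns \cite{Wa,PR}. Apply this to the polynomials $p_l$ and $p_l^2-(r/n^2)^2|p|^2$, where $r=1,\dots,n^2$. The sign pattern determines each coordinate of $p/|p|$ up to $n^{-2}$. So the possible vectors $x'/|x'|$ have an $n^{-3/2}$-net of cardinality $n^C$ that is independent of $a_j$.

Now use the subgaussian tail bound for $A_{jj}$ and for each point of the net. With probability at least $1-n^C\exp(-cL^{4/3})$ we obtain the required estimate for all $j$. Hence $\max_j|g_j|\le L$.

\subsection{Characteristic functions}

Let $\bar\xi$ be the difference of two independent copies of $\xi$. Since $\E\bar\xi^2=2$, the event $1\le|\bar\xi|\le C_1$ has probability at least $c$. Denoting by $\bar\E$ the expectation conditioned on this event, we have
\[
|\phi(t)|\le\exp\big(-\tfrac12\E(1-\cos t\bar\xi)\big)\le\exp\big(-c\,\bar\E\dist(t\bar\xi,2\pi\Z)^2\big).
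\]
Therefore, for every set $J$ with $|J|\le m$,
\begin{equation}\label{eq:LO}
\prod_{j\notin J}|\phi(\theta\cdot g_j)|\le C\exp\big(-cn\min(|\theta|^2,L^{-4})\big)\qquad\text{if }|\theta|<D(V)/C_1.
\end{equation}

\subsection{A net for a level set of the least common denominator}

If $\max_j|g_j|\le L$, then $D(V)\ge1/L$. Indeed, for $|\theta|\le1/L$ the average in the definition of $D(V)$ equals $|\theta|^2$.

Fix $D\in[1/L,D_0]$. Let $\Sigma_D$ be the set of matrices $\Gamma=\sqrt n\,V$ with $\max_j|g_j|\le L$ and $D\le D(V)<2D$. Put $h=L^{-2}/D$. We claim that $\Sigma_D$ contains an $h\sqrt n$-net, in the Hilbert--Schmidt norm, of cardinality at most
\begin{equation}\label{eq:net}
(C/L)^n\,h^{-mn}.
\end{equation}

To see this, fix an $L^{-2}$-net of the annulus $D\le|\theta|\le2D$. It needs at most $e^n$ points. If $\Gamma'$ is within $h\sqrt n$ of $\Sigma_D$, then $\|\Gamma'\|\le2\sqrt n$, and $\dist(\Gamma'\theta,2\pi\Z^n)\le4L^{-2}\sqrt n$ for some $\theta$ in this net.

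For a given $\theta$, at most $(C(1+D))^n$ lattice points can occur. So $\Gamma'\theta/|\theta|$ lies in a set of volume at most $(C(1+D)L^{-2}/D)^n\le(C/L)^n$. The other $m-1$ directions contribute a factor $C^n$. Thus the $h\sqrt n$-neighborhood of $\Sigma_D$ has volume at most $(C/L)^n$. A ball of radius $h\sqrt n/2$ has volume at least $(ch)^{mn}$, and \eqref{eq:net} follows.

\subsection{Proof of Theorem~\ref{thm:reg}}

Suppose that a pair as in the theorem has $\sqrt n\,V\in\Sigma_D$. Approximate $\sqrt n\,V$ by a point $\Gamma_0$ of the net. Approximate $M$ within $h$ by a point $M_0$ of a fixed set of cardinality $(C/h)^{m^2}\le e^n$. Let $X_l$ be the rows of $A\Gamma_0-\sqrt n\,\Gamma_0M_0$, and put $t=h\sqrt n$. Then $\sum_{l\ne i}|X_l|^2\le Cnt^2$.

Fix $\Gamma_0$ and $M_0$, so that the $X_l$ are independent. The expectation $\E\exp(-|X_l|^2/2t^2)$ is the average of the characteristic function of $X_l$ over $\theta\sim N(0,t^{-2}I_m)$. We use \eqref{eq:LO} for $|\theta|<D/C_1$, and the bound $1$ elsewhere. Since $tD=L^{-2}\sqrt n$ and $h\ge L^{-2}e^{-n/L^5}$, we get
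\[
\E\exp(-|X_l|^2/2t^2)\le Ct^mn^{-m/2}+n^Ce^{-cn/L^4}\le Ch^m.
\]
By Markov's inequality, $\P\{\sum_{l\ne i}|X_l|^2\le Cnt^2\}\le C^nh^{m(n-1)}$. Note that $h^{-m}\le e^n$. A union bound over $\Gamma_0$, $M_0$ and at most $n$ dyadic values of $D$ gives total probability $(C/L)^n$. This completes the proof. \qed

\subsection{High frequencies}

The bound on $D(V)$ will be used only through the next lemma.

\begin{lemma}[High frequencies are negligible]\label{lem:high}
Under Assumption~\ref{B}, every regular pair satisfies
\[
\int_{|\theta|\ge L^2}\prod_{j\notin J}|\phi(\theta\cdot V_j)|\,d\theta\le e^{-L^3}\qquad\text{whenever }|J|\le m.
\]
In particular, the density of $V^\tran a_i$ is bounded by $n$.
\end{lemma}

\begin{proof}
Suppose first that $\xi$ has a Gaussian component. By \eqref{eq:LO}, the range $L^2\le|\theta|\le D_0$ contributes at most $Ce^{-cL^4}+CD_0^me^{-cn/L^4}$. For $|\theta|\ge D_0$ the integrand is at most $e^{-\sigma^2|\theta|^2/4}\le e^{-|\theta|/4}$.

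Now suppose that $\xi$ has a density bounded by $K$. Then $|\phi(t)|\le e^{-c\min(t^2,1)}$ and $\int|\phi|^2\le2\pi K$. By the Cauchy--Binet formula there are two disjoint sets of $m$ rows of $V$, both outside $J$, whose determinants are at least $n^{-m}$ in absolute value. By the Cauchy--Schwarz inequality, the product of the corresponding $2m$ factors has integral at most $Cn^m$. The product of the other factors is at most $C\exp(-c\min(|\theta|^2,n/L^2))\le Ce^{-cL^4}$.

The last claim follows by Fourier inversion.
\end{proof}

\section{Averaging over the conditioned rows}\label{s:rows}

We turn to Theorem~\ref{thm:comp}. Until the end of Section~\ref{s:comp}, Assumption~\ref{B} is in force and $(V,M)$ is a fixed regular pair.

\subsection{Factorization over the rows}

Put
\[
\omega_{ij}=\sum_a\bar\psi_{ia}\psi_{ja},\qquad
\JJ=\sum_{i,j}(V_i\cdot V_j)\,\omega_{ij}=\sum_{a,b\le m}\Big(\sum_iV_{ib}\bar\psi_{ia}\Big)\Big(\sum_jV_{jb}\psi_{ja}\Big).
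\]
Let $\OO$ be the product of the $m^2$ terms of the last sum. It is the coefficient of $t^{m^2}$ in $e^{t\JJ}$, and it satisfies
\begin{equation}\label{eq:kill}
\OO\sum_jV_{jb}\,\omega_{ij}=0\qquad\text{for all }i,b.
\end{equation}
The coefficient of $t^m$ in $\det(X+tVV^\tran)$ is $\det(W^\tran XW)$. So \eqref{eq:berezin} and the independence of the rows yield
\begin{equation}\label{eq:fact}
\ZZ_A(V,M)=\int\OO\,\exp\Big(-\sum_j\bar\psi_j^\tran Z\psi_j\Big)\prod_i\RR_i .
\end{equation}
Here $\RR_i$ is the integral of $\exp(\sum_jA_{ij}\omega_{ij}/\sqrt n)$ against the density of the row $a_i$, over the affine space $V^\tran a_i=y_i$. By Fourier inversion,
\begin{equation}\label{eq:Ri}
\RR_i=(2\pi)^{-m}\int_{\R^m}e^{-\ii\theta\cdot y_i}\prod_j\E\exp\Big(\xi\,\frac{\ii\theta\cdot g_j+\omega_{ij}}{\sqrt n}\Big)\,d\theta .
\end{equation}
This holds for almost every value of $y_i$. Since $g_i\ne0$ for almost every $V$, it holds for almost every regular pair.

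\subsection{An Edgeworth expansion in the exterior algebra}

Let $\kappa_p$ be the cumulants of $\xi$. Let $\E_\theta$ and $\operatorname{Cov}_\theta$ denote the mean and the bilinear covariance with respect to $\theta\sim N(0,I_m)$. Set
\[
t_{ij}=(y_i+\ii\theta)\cdot g_j+\omega_{ij}.
\]

\begin{lemma}[Product of the row factors]\label{lem:rows}
We have
\[
\OO\prod_i\RR_i=\OO\,\exp\Big(\frac1{2n}\sum_{i,j}\omega_{ij}^2+\PP\Big)\prod_i\gamma(y_i),
\]
where $\PP$ is an even element of degree at most $2m$, and
\begin{equation}\label{eq:P}
\PP=\frac{\kappa_3}{6n^{3/2}}\sum_{i,j}\E_\theta t_{ij}^3+\frac{\kappa_4}{24n^2}\sum_{i,j}\E_\theta t_{ij}^4+\frac{\kappa_3^2}{72n^3}\sum_{i,j,l}\operatorname{Cov}_\theta(t_{ij}^3,t_{il}^3)+O(L^Cn^{-1/2}).
\end{equation}
The sums in \eqref{eq:P} are over distinct indices. For Gaussian entries one can take $\PP=0$.
\end{lemma}

\begin{proof}
Fix $i$. A product of more than $m$ of the elements $\omega_{i1},\dots,\omega_{in}$ vanishes. So the product in \eqref{eq:Ri} expands into at most $n^C$ terms, in each of which all but at most $m$ factors equal $\phi(\theta\cdot V_j)$. By Lemma~\ref{lem:high}, restricting the integral to the cube $[-L^2,L^2]^m$ causes an error $O(n^Ce^{-L^3})$.

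The series $\Lambda(x)=\sum_{p\ge3}\kappa_px^p/p!$ converges for $|x|\le c$. On the cube, the integrand is the exponential of
\[
-\ii\theta\cdot y_i-\frac{\theta\cdot\theta}2+\frac\ii n\sum_j(\theta\cdot g_j)\,\omega_{ij}+\frac1{2n}\sum_j\omega_{ij}^2+\sum_j\Lambda\Big(\frac{\ii\theta\cdot g_j+\omega_{ij}}{\sqrt n}\Big).
\]
After multiplication by $\OO$, the third term can be deleted by \eqref{eq:kill}. For Gaussian entries $\Lambda=0$ and no truncation is needed, which proves the last claim.

In general, the last sum is analytic in $\theta$ and is $O(L^Cn^{-1/2})$ for complex $\theta$ with $|\theta|\le CL^2$. Shift the cube by $-\ii y_i$, one coordinate at a time. Since $|y_i|\le CL$, the connecting segments contribute $O(e^{-L^4/4})$. Since $\gamma(y_i)\ge e^{-CL^2}$, we arrive at
\[
\OO\RR_i=\OO\,\gamma(y_i)\exp\Big(\frac1{2n}\sum_j\omega_{ij}^2\Big)\Big[\E_\theta\mathbf 1_{\|\theta\|_\infty\le L^2}\exp\Big(\sum_j\Lambda(t_{ij}/\sqrt n)\Big)+O(e^{-L})\Big].
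\]
The bracket is a polynomial in $\omega_{i1},\dots,\omega_{in}$, and it equals $1+O(L^Cn^{-1/2})$. So its logarithm is well defined and has degree at most $2m$. Put $X_p=\kappa_pn^{-p/2}\sum_jt_{ij}^p/p!$. By Taylor expansion, the logarithm equals
\[
\E_\theta X_3+\E_\theta X_4+\tfrac12\operatorname{Cov}_\theta(X_3,X_3)+O(L^Cn^{-3/2}).
\]
We sum over $i$ and move the terms with a repeated index into the error.
\end{proof}

Let $\PP_3$ be the first term in \eqref{eq:P}. Counting terms, we see that
\begin{equation}\label{eq:norms}
\|\PP\|\le L^C\sqrt n,\qquad \|\PP-\PP_3\|\le L^C,\qquad \|\PP\|_\loc+\|\PP_3\|_\loc\le L^Cn^{-1/2},\qquad \|\JJ\|_\loc\le CL^2.
\end{equation}

\subsection{Decoupling the sites}

Let $Q$ be a skew-symmetric $m\times m$ matrix whose entries above the diagonal are independent complex Gaussians with $\E|Q_{ab}|^2=1/n$. Define
\[
\KK=\begin{bmatrix}Q&-Z\\ Z&Q^*\end{bmatrix},\qquad \Sc=\frac12\sum_j\Psi_j^\tran\KK\Psi_j,\qquad \eta=\|\KK\KK^*-I\|.
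\]
We have $\frac12\sum_{i,j}\omega_{ij}^2=-\sum_{a<b}(\sum_i\bar\psi_{ia}\bar\psi_{ib})(\sum_j\psi_{ja}\psi_{jb})$. Also, $\E\exp(Q_{ab}x+\bar Q_{ab}y)=e^{xy/n}$ for even elements $x,y$. Therefore \eqref{eq:fact} and Lemma~\ref{lem:rows} give
\begin{equation}\label{eq:diff}
\ZZ_A(V,M)-\ZZ_G(V,M)=\prod_i\gamma(y_i)\cdot\E_Q\int\OO\,e^{\Sc}\,(e^{\PP}-1).
\end{equation}
The upper blocks of $\KK\KK^*$ show that
\begin{equation}\label{eq:blocks}
\|QQ^*+Z\bar Z-I\|\le\eta,\qquad\|Q\bar Z-ZQ\|\le\eta.
\end{equation}

A complex skew-symmetric matrix is unitarily congruent to a direct sum of $2\times2$ blocks. In particular, the singular values of $\KK$ are $s_1,\dots,s_m$, each taken twice. After a unitary change of generators at each site, the generators split into $mn$ \emph{couples}, and $\Sc$ is the sum of the products of these couples with coefficients $s_l$. We call this the \emph{coupled basis}. Passing to it multiplies the integral by a unimodular number. The norms in the coupled basis, computed with weight $4$ in place of $8m$, do not exceed the original norms.

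\section{The non-Gaussian terms cancel}\label{s:cancel}

In this section we fix $Q$ with $\eta\le1/2$, so that $1/2\le s_l\le2$. Write $\av X=\int Xe^{\Sc}\big/\int e^{\Sc}$. Under this average different sites are independent, and the covariance at each site is $-\KK^{-1}$. We keep the letter $\Delta$ for the quantity in Theorem~\ref{thm:comp}, and allow the power of $L$ in it to grow from line to line.

\begin{proposition}[Effect of the non-Gaussian terms]\label{prop:cancel}
We have $|\av{\OO(e^\PP-1)}|\le L^C(\Delta+\eta)\,e^{\Delta}$.
\end{proposition}

The norm of $\PP$ may be as large as $\sqrt n$, so the power series of $e^\PP$ is of no use. We will expand the logarithm of the average instead.

\subsection{Step 1: a zero-free estimate}

\begin{lemma}[Locally small perturbations]\label{lem:zero}
Let $X$ be an even element with zero constant term and $\|X\|_\loc\le1/4$. Then $4^{-mn}\le|\int e^{\Sc+X}|\le4^{mn}$.
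\end{lemma}

\begin{proof}
We work in the coupled basis. For a set $T$ of generators, let $F(T)$ be the coefficient of $\Psi_T$ in $e^{\Sc+X}$. Let $T^\circ$ be the union of the couples contained in $T$. We prove by induction on $|T|$ that
\begin{enumerate}
\item $|F(T)|\le|F(T^\circ)|$;
\item if $T=T^\circ$ and $U\subset T$ is a couple, then $\frac14|F(T\setminus U)|\le|F(T)|\le4|F(T\setminus U)|$.
\end{enumerate}
Since $F(\emptyset)=1$, the lemma follows from (2).

If $T\ne T^\circ$, pick a generator $\psi\in T\setminus T^\circ$ and put $T_0=T^\circ$. Otherwise pick $\psi\in U$ and put $T_0=T\setminus U$. Let $x'_I$ be the coefficients of $\Sc+X$. Then $e^{\Sc+X}=\prod_I(1+x'_I\Psi_I)$, and so
\[
F(T)=\sum_{I:\ \psi\in I\subset T}\pm x'_I\,F(T\setminus I).
\]
For each $I$ in this sum, $(T\setminus I)^\circ$ is obtained from $T_0$ by deleting at most $|I|$ couples. The induction hypothesis gives $|F(T\setminus I)|\le4^{|I|}|F(T_0)|$. So the terms of $X$ contribute at most $\frac14|F(T_0)|$ in absolute value. The element $\Sc$ contributes nothing in the first case, and $\pm s_lF(T_0)$ in the second. Both claims follow.
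\end{proof}

\subsection{Step 2: only two cumulants matter}

Fix $t\in\CC$ with $|t|=L^{-3}$, and let $\av X_t=\av{Xe^{t\JJ}}/\av{e^{t\JJ}}$. Let $\KK_t$ be the matrix $\KK$ with $Z$ replaced by $Z-t$. The quadratic form $\Sc+t\JJ$ has matrix $\KK\otimes(I-VV^\tran)+\KK_t\otimes VV^\tran$. Hence
\begin{equation}\label{eq:etJ}
\av{e^{t\JJ}}=(\Pf\KK_t/\Pf\KK)^m=1+o(1),
\end{equation}
and the covariances of $\av\cdot_t$ and $\av\cdot$ differ by $O(L^2/n)$ in each entry.

By \eqref{eq:norms} and Lemma~\ref{lem:zero}, we have $\big|\log|\av{e^{x\PP}}_t|\big|\le Cn$ for all complex $x$ with $|x|\le\sqrt n/L^C$. The constant term of $x\PP$ is harmless here, since it is at most $n$. So $\log\av{e^{x\PP}}_t$ is analytic in this disc. By the Borel--Carath\'eodory inequality, its $p$-th Taylor coefficient is at most $Cn(L^C/\sqrt n)^p$. Writing $\av{X;Y}=\av{XY}-\av X\av Y$, we obtain
\begin{equation}\label{eq:cum}
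\log\av{e^\PP}_t=\av\PP_t+\tfrac12\av{\PP;\PP}_t+O(L^Cn^{-1/2}).
\end{equation}

Let us remove the dependence on $t$. The monomials of $\PP$ have bounded degree. By Wick's rule, their averages change by $O(L^2/n)$ when $t$ is replaced by $0$. Thus $\av\PP_t=\av\PP+O(L^Cn^{-1/2})$.

Next, expand $\av{\PP;\PP}_t$ over pairs of monomials. If two even monomials have no common site, a pairing that connects them must do so at least twice. Their covariance is therefore $O(L^4/n^2)$, and such pairs contribute $O(L^C/n)$ in total. The pairs with a common site have total weight at most $2m\|\PP\|\|\PP\|_\loc\le L^C$. For them, replacing $t$ by $0$ costs $O(L^C/n)$.

The same count gives $|\av{X;Y}|\le C\|X\|\|Y\|_\loc$ for even $X,Y$ of degree at most $2m$. So by \eqref{eq:norms} we may replace $\PP$ by $\PP_3$ in the second cumulant. Now \eqref{eq:cum} becomes
\begin{equation}\label{eq:cum2}
\log\av{e^\PP}_t=\av\PP+\tfrac12\av{\PP_3;\PP_3}+O(L^Cn^{-1/2}).
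\end{equation}

\subsection{Step 3: the third moment}

Let $i\ne j$. The element $t_{ij}$ changes sign when $(g_j,\Psi_j)$ does. It also changes sign when $(g_i,\Psi_i,\theta)$ does. The averages $\av\cdot$ and $\E_\theta$ are invariant under the sign changes of $\Psi_i$, $\Psi_j$ and $\theta$.

Hence $\av{\E_\theta t_{ij}^3}$ is a fixed polynomial in $g_i,g_j$ with bounded coefficients, which is odd and of degree at most $3$ in each of the two variables. The average of an odd monomial of degree at most $3$ over $g_1,\dots,g_n$ is at most $d(V)$ in absolute value. Therefore
\[
\av{\PP_3}=O\big(\sqrt n\,d(V)^2+L^Cn^{-1/2}\big).
\]

In the third sum of \eqref{eq:P}, the average of each term is odd and of degree at most $3$ in $g_j$. Summing over $j$ first, we see that this sum contributes $O(L^C(d(V)+1/n))$ to $\av\PP$.

Finally, $\av{\PP_3;\PP_3}$ is a multiple of $n^{-3}\sum\av{\E_\theta t_{ij}^3;\E_\theta t_{i'j'}^3}$. A term vanishes if $\{i,j\}$ and $\{i',j'\}$ are disjoint, and there are only $O(n^2)$ terms where these sets coincide. In each remaining term some index occurs exactly once, and the term is odd and of degree at most $3$ in the corresponding row of $V$. Summing over this index first gives $O(L^C(d(V)+1/n))$ again.

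Since $d\le n^{-1/2}+\sqrt n\,d^2$, all contributions considered in this step are at most $\Delta$.

\subsection{Step 4: the fourth moment}

For $i\ne j$, the average $\av{\E_\theta t_{ij}^4}$ is a polynomial in $g_i,g_j$ with bounded coefficients, of degree at most $4$ in each. In the sum over $i,j$ we may therefore replace $g_i,g_j$ by independent standard normal vectors $g,g'$, with an error at most $\Delta$. What remains is $\kappa_4$ times the coefficient of $x^4$ in
\begin{equation}\label{eq:gen}
\E\exp\big(x\,(M^\tran g+\ii\theta)\cdot g'\big)\cdot\av{e^{x\omega_{12}}}.
\end{equation}

The Gaussian vector $w=M^\tran g+\ii\theta$ satisfies $\E ww^\tran=M^\tran M-I$. So the first factor is
\[
\E\exp(x^2\,w\cdot w/2)=\det\big(I+x^2(I-M^\tran M)\big)^{-1/2}.
\]
By Schur's theorem, $M$ is unitarily similar to $Z+N$ with $\|N\|_\HS=\nu(M)$. Replacing $M^\tran M$ by $Z\bar Z$ thus changes the coefficients up to order $x^4$ by $O(\nu(M))$.

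The second factor depends only on the covariances $\av{\bar\psi_1\bar\psi_1^\tran}$ and $\av{\psi_2\psi_2^\tran}$. Since $\KK^{-1}=\KK^*+O(\eta)$, these are $\bar Q+O(\eta)$ and $-Q+O(\eta)$. Let us drop the errors. Write $Q=U\Sigma U^\tran$, where $U$ is unitary and $\Sigma$ is a direct sum of skew-symmetric $2\times2$ blocks with upper entries $q_1,\dots,q_k\ge0$. The substitution $\psi=U\psi'$, $\bar\psi=\bar U\bar\psi'$ preserves $\omega_{12}$ and turns the covariances into $\Sigma$ and $-\Sigma$. The block with indices $a,b$ contributes the factor
\[
1-x^2\av{\bar\psi'_{1a}\bar\psi'_{1b}}\av{\psi'_{2a}\psi'_{2b}}=1+x^2q_l^2.
\]
The product of these factors is $\det(I+x^2QQ^*)^{1/2}$. By \eqref{eq:blocks}, up to errors $O(\eta)$ in the coefficients, it equals
\[
\det\big(I+x^2(I-Z\bar Z)\big)^{1/2}.
\]
So the two factors in \eqref{eq:gen} cancel, and the coefficient of $x^4$ is $O(\nu(M)+\eta)$.

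\subsection{Proof of Proposition~\ref{prop:cancel}}

By \eqref{eq:cum2} and Steps 3 and 4, we have $|\log\av{e^\PP}_t|\le\Delta+C\eta$ whenever $|t|=L^{-3}$. Cauchy's formula gives
\[
\av{\OO(e^\PP-1)}=\frac1{2\pi\ii}\oint_{|t|=L^{-3}}\av{e^{t\JJ}}\big(\av{e^\PP}_t-1\big)\frac{dt}{t^{m^2+1}}.
\]
It remains to use \eqref{eq:etJ}. \qed

\section{Proof of Theorem~\ref{thm:comp} on the comparison of densities}\label{s:comp}

We have to average over $Q$ in \eqref{eq:diff}. Since $\sum_ls_l^2=\|Q\|_\HS^2+\|Z\|_\HS^2$, the density of $Q$ is
\begin{equation}\label{eq:densQ}
N_0\exp\Big(-\frac n2\sum_l(s_l^2-1)\Big),\qquad N_0=\Big(\frac n\pi\Big)^{k(2k-1)}\exp\Big(\frac n2(\|Z\|_\HS^2-m)\Big).
\end{equation}

\subsection{Far from unitary matrices}

In the coupled basis we have $|\int\Psi_Ie^\Sc|\le2^{|I|}\prod_l\max(s_l,1/2)^n$ for every monomial $\Psi_I$. Also, $\|\OO(e^\PP-1)\|\le\exp(L^C\sqrt n)$ by \eqref{eq:norms}.

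The function $s^2-1-\log\max(s^2,1/4)$ is non-negative, and it is at least $c(1+s^2)$ when $|s^2-1|\ge1/2$. By \eqref{eq:densQ}, the region $\eta>1/2$ contributes to the expectation in \eqref{eq:diff} at most
\begin{equation}\label{eq:far}
N_0\exp(L^C\sqrt n)\int e^{-cn(1+\|Q\|_\HS^2)}\,dQ\le e^{-cn}\,\Theta .
\end{equation}

\subsection{Near unitary matrices}

The integrand is complex. We need to know that taking absolute values loses only a constant factor.

\begin{lemma}[Volume of the almost unitary region]\label{lem:vol}
For $0<h\le1$, the set $\{Q:\eta\le h\}$ has volume at most
$Ch^{2k(k-1)+k^2}\prod_{a<b\le k}\min(1,h/|z_a-z_b|)^2$.
\end{lemma}

\begin{proof}
Split $Q$ into $k\times k$ blocks, and let $R$ be the upper right block. Put $Y=\diag(z_1,\dots,z_k)$ and $T=(I-Y\bar Y)^{1/2}$, so that $\|T^{-1}\|\le C$.

By \eqref{eq:blocks}, $|Q_{ab}||z_a-\bar z_b|\le h$. So the two diagonal blocks are $O(h)$, which gives the factor $h^{2k(k-1)}$. Moreover, $[R,Y]=O(h)$ and $RR^*=T^2+O(h)$.

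In polar coordinates $R=H^{1/2}U$, the Lebesgue measure is a constant multiple of $dH\,dU$, where $dU$ is the Haar measure on the unitary group. The Hermitian matrix $H=T^2+O(h)$ gives the factor $h^{k^2}$. Since $H^{1/2}=T+O(h)$ and $T$ commutes with $Y$, we have $[U,Y]=O(h)$.

It remains to bound the measure of such $U$. Cover the unitary group by $O(1)$ sets of diameter $1$. If $U_0$ and $U$ lie in the same set and both satisfy the commutator bound, then so does $U_0^{-1}U$. Thus we may assume that $\|U-I\|\le1$. There the Haar measure has a bounded density in the skew-Hermitian coordinate $X=I-2(U+I)^{-1}$. We have $[X,Y]=O(h)$, so $|X_{ab}|\le C\min(1,h/|z_a-z_b|)$. The lemma follows.
\end{proof}

We have $|\int e^\Sc|=\prod_ls_l^n$. For $\eta\le1/2$, the product of this number and the density \eqref{eq:densQ} is at most $N_0e^{-cn\eta^2}$. Summing Lemma~\ref{lem:vol} over dyadic $h\ge n^{-1/2}$, we get
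\[
\E_Q\,\mathbf 1_{\eta\le1/2}\,(1+\sqrt n\,\eta)\Big|\int e^\Sc\Big|\le CN_0\,n^{-k(k-1)-k^2/2}\prod_{a<b\le k}\frac1{1+|\lambda_a-\lambda_b|^2}\le C\Theta .
\]
By Proposition~\ref{prop:cancel} and \eqref{eq:far}, the expectation in \eqref{eq:diff} is at most $L^C\Delta e^\Delta\Theta$ in absolute value. Dividing by \eqref{eq:ZG} and increasing the power of $L$ in $\Delta$, we obtain Theorem~\ref{thm:comp}. \qed

\section{Proof of Theorem~\ref{thm:gen} for general distributions}\label{s:gen}

Let $G$ be independent of $A$, and put $\tilde A=\sqrt{1-\sigma^2}\,A+\sigma G$. This matrix satisfies Assumption~\ref{B}, with a larger $K$, so \eqref{eq:main} holds for it. Also, $\|A-\tilde A\|\le C\sigma\sqrt n$ with probability at least $1-2e^{-n}$.

The eigenpairs of a non-normal matrix can be very sensitive, so we still have to show that such a perturbation barely moves them. We do this by bounding the area of the pseudospectrum, a device also used in \cite{BKMS}. Let $\DD'$ be the domain $\DD$ with $\delta/2$ in place of $\delta$. We apply the previous results in $\DD'$, for tuples of size $1$, $2$ and $k$, with a common $\alpha$.

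\begin{lemma}[Area of the pseudospectrum]\label{lem:area}
Let $t=e^{-3L}$. With probability at least $1-n^Ce^{-L}$, the set $\{z\in\DD':s_{\min}(\tilde A/\sqrt n-z)\le2t\}$ has area at most $e^Lt^2$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the event of Theorem~\ref{thm:reg} for $\tilde A$ and $k=1$. Fix $z\in\DD'$ and put $\lambda=\sqrt n\,z$. Almost surely $\lambda$ is not an eigenvalue of $\tilde A$ or of any principal submatrix.

Suppose that $\Omega$ holds and $z$ belongs to the set in question. Then some row $i$ of $\tilde A-\lambda$ is within $2tn$ of the span of the other rows. The unit vector $w$ annihilated by these other rows satisfies $|(\tilde A-\lambda)w|\le2tn$. Choose its phase so that $w=x+\ii y$ with $x\perp y$ and $|y|\le|x|$. The imaginary part of $(\tilde A-\lambda)w$ is $(\tilde A-\re\lambda)y-(\im\lambda)x$, which forces $|y|\ge c$.

Let $V$ have columns $x/|x|$ and $y/|y|$. Let $M$ be the real $2\times2$ matrix for which $V^\tran w$ is an eigenvector with eigenvalue $z$. Then $\tilde AV-\sqrt n\,VM$ vanishes outside row $i$, and this row has norm $|V^\tran\tilde a_i-y_i|\le Ctn$. So $(V,M)$ is regular.

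This pair is determined by the rows other than $i$. By Lemma~\ref{lem:high}, the probability that it is regular and $|V^\tran\tilde a_i-y_i|\le Ctn$ is at most $Cn^3t^2$. Summing over $i$ and integrating over $z$, we see that the expected area on $\Omega$ is at most $Cn^4t^2$. Markov's inequality completes the proof.
\end{proof}

Apply \eqref{eq:main} to pairs of eigenvalues, and use Lemma~\ref{lem:gin}. With probability at least $1-2e^{-L/2}$, the eigenvalues of $\tilde A/\sqrt n$ in $\DD'$ are simple and $e^{-L}$-separated. Assume that this holds, along with the conclusion of Lemma~\ref{lem:area} and the bounds $\|A\|,\|G\|\le C\sqrt n$.

Let $z_0\in\DD$. We claim that $s_{\min}(\tilde A/\sqrt n-z)>t$ on some circle centered at $z_0$ with radius in $[e^{-L}/4,e^{-L}/3]$. Suppose not. Since $s_{\min}$ is $1$-Lipschitz in $z$, the set in Lemma~\ref{lem:area} would then contain $ce^{-L}/t$ disjoint discs of radius $t$. Their total area is at least $ce^{2L}t^2$, a contradiction.

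On this circle the resolvents of $A/\sqrt n$ and $\tilde A/\sqrt n$ differ by at most $C\sigma t^{-2}$. So do their Riesz projections, which must then have the same rank. By the separation, this rank is at most one. If it is one, the two unit eigenvectors are within $C\sigma t^{-2}$ of each other up to phase, and hence so are the two eigenvalues.

Now take for $z_0$ an eigenvalue of either matrix. We conclude that the eigenvalues of $A$ in $\sqrt n\,\DD$ are simple. Moreover, each bulk eigenpair of either matrix has a partner among the eigenpairs of the other, at distance at most $\sqrt\sigma$. Distinct eigenpairs have distinct partners. Since $k\sqrt\sigma<\exp(-n^{1-\e})$, we obtain
\[
\mu_A(S)\le\mu_{\tilde A}(S^+)+3n^ke^{-L/2},\qquad \mu_{\tilde A}(S)\le\mu_A(S^+)+3n^ke^{-L/2}.
\]
Theorem~\ref{thm:gen} follows from \eqref{eq:main} for $\tilde A$, applied with $\e/2$ in place of $\e$. \qed

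\section{Proofs of the corollaries}\label{s:cor}

\subsection{Proof of Corollary~\ref{cor:unif}}

Let $k=1$. Up to phase, a unit vector in $\CC^n$ can be written as $V(\cos\varphi,\ii\sin\varphi)^\tran$, where $V$ has two orthonormal real columns and $\varphi\in[0,\pi/4]$. If the law of the vector is invariant under real rotations, $V$ can be taken uniform and independent of $\varphi$. This applies to a vector $v$ drawn from $\mu_G$ restricted to the bulk and normalized. It also applies to $u$, whose angle we call $\varphi'$. We couple the two vectors by using the same $V$.

For the eigenvector, a direct computation gives $\nu(M)=\im z\,(\cot\varphi-\tan\varphi)$. For $u$ we have $\cos2\varphi'=|u\cdot u|$. By \eqref{eq:muG} and concentration on the sphere, both angles are within $n^{-1/2+\e/2}$ of $\pi/4$, except with probability $e^{-L}$. Then
\[
|v_j-u_j|\le|\varphi-\varphi'|\,|V_j|\le Cn^{-1/2+\e/2}|u_j|\qquad\text{for all }j.
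\]
Moreover, $\min_j|u_j|\ge e^{-L}$ except with probability $n^2e^{-2L}$. On these events, every vector $v'$ within $\exp(-n^{1-\e})$ of $v$ satisfies $v'\approx u$.

All this remains true when the bulk is enlarged by $\exp(-n^{1-\e})$. By Lemma~\ref{lem:gin}, the mass of the enlarged bulk under $\mu_G$ is $(1+o(1))|\DD|n/\pi$. It remains to apply Theorem~\ref{thm:gen} to $S=\sqrt n\,\DD\times T$. \qed

\subsection{Proof of Corollary~\ref{cor:nogaps}}

The numbers $n|u_j|^2$ are distributed as $n$ independent standard exponential variables divided by their average. Fix $x,\tau>0$. By Chernoff's bound, the number of these variables below $x\ell/n$ is within $\tau\ell$ of $x\ell$, except with probability $o(1/n)$.

Applying this on a fine grid of $x\in(0,2]$, we see that the $\ell$ smallest values of $|u_j|^2$ sum to $(1+o(1))\ell^2/2n^2$ with probability $1-o(1/n)$. A union bound gives $n\|u\|_\infty^2\le(2+o(1))\log n$ with probability $1-o(1/n)$. Both estimates pass from $u$ to any $v\approx u$. Corollary~\ref{cor:unif} completes the proof. \qed

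\subsection{Proof of Corollary~\ref{cor:gap}}

Let $N$ be the number of unordered pairs of bulk eigenvalues at distance at most $s=tn^{-1/4}$. Its $p$-th factorial moment is a finite linear combination of values of $\mu_A$, for tuples of size at most $2p$. By Theorem~\ref{thm:gen} and Lemma~\ref{lem:gin}, we may compute its limit from the functions $\rho_k$.

Split a configuration of $p$ close pairs into connected groups. A group of $q$ points contributes a factor $O(ns^{2(q-1)+q(q-1)})$. This is $O(1)$ for $q=2$ and $o(1)$ for $q\ge3$, so only disjoint pairs matter. The configurations in which two pairs are within $n^{1/4}$ of each other contribute $o(1)$.

For the remaining configurations, the determinant $\rho_{2p}$ factorizes up to an exponentially small error. Each pair contributes
\[
(1+o(1))\,\frac{n|\DD|}{2\pi^2}\int_{|x|\le s}\big(1-e^{-|x|^2}\big)\,d^2x\ \longrightarrow\ \frac{|\DD|\,t^4}{4\pi}.
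\]
So $N$ converges to a Poisson variable with this mean. Since $\{n^{1/4}s_n>t\}=\{N=0\}$, the corollary is proved. \qed

\end{document}
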